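# Clar and Fries numbers of fullerenes, and shortest disjoint paths in planar graphs, in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm for the Clar number and the Fries number of an arbitrary fullerene. The two numbers are read off from the highest and the lowest degree of one polynomial, which is an average of Pfaffians. The algorithm applies to all 2-connected cubic plane graphs and is fixed-parameter tractable in the number of non-hexagonal faces. We also show that the Fries number of a general plane graph is NP-hard.

The Pfaffians select systems of curves by a topological condition modulo 3. Replacing roots of unity by SL₂ matrices selects curves by isotopy class. This gives a polynomial algorithm for vertex-disjoint paths of minimum total length in undirected planar graphs, for any fixed number of terminal pairs and polynomially bounded lengths.

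## 1. Introduction

A face of a plane graph is *alternating* for a perfect matching M if every second edge of its boundary is in M. The *Fries number* is the largest number of faces that alternate for one perfect matching. The *Clar number* is the largest number of pairwise disjoint such faces. A *fullerene* is a 3-connected cubic plane graph with twelve pentagonal faces and all other faces hexagonal.

### Previous results

For bipartite plane graphs, both numbers can be computed by linear programming (Abeledo and Atkinson [1]) and by network flows (Bérczi-Kovács and Frank [2]). Fullerenes are not bipartite.

Bérczi-Kovács and Bernáth [3] proved that the Clar number of a general plane graph is NP-hard. They also gave an algorithm with running time 3^{|J|}·poly(n), where J is a shortest odd join in the dual graph. This is not polynomial for fullerenes, and they left that case open. For the Fries number of fullerenes, integer and quadratic programs are known (see [2]). The paper [2] lists two complexity questions as open: the Clar number when there are few odd faces, with fullerenes as the example, and the Fries number of general plane graphs.

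### New results

Let G be a simple 2-connected cubic plane graph on n vertices. Fix a set of k *special* faces that contains every non-hexagonal face. Euler's formula gives k ≥ 1. Call the other faces *regular*, and let Cl(G) and Fr(G) count regular faces only.

Odd faces never alternate, so for a fullerene with its pentagons special these are the usual numbers. The outer face can be excluded by declaring it special.

**Theorem 1.** Cl(G) and Fr(G) can be computed deterministically with O(3^k n⁴) arithmetic operations on numbers of polynomial size. Optimal sets of faces and their perfect matchings can be found at the cost of a further factor O(n). In particular, both problems are solvable in polynomial time for fullerenes.

**Theorem 2.** Computing the Fries number of a 2-connected plane graph is NP-hard.

Our proof turns the Clar problem into a search for a shortest system of curves joining the pentagons, subject to a topological condition. The classical problem of this kind is *min-sum disjoint paths*: join p given pairs of terminals by vertex-disjoint paths of minimum total length.

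For p = 2, Björklund and Husfeldt [4] gave a randomized polynomial algorithm. In planar graphs, polynomial algorithms were known for terminals on one face and for certain arrangements on two faces [5, 6], and for grids [7]. As noted in [8], the case p = 3 was open even for planar graphs. (The problem differs from *disjoint shortest paths* [8, 9], where every path must itself be a shortest path.)

**Theorem 3.** Let an undirected n-vertex graph be embedded in an orientable surface of genus g, with edge lengths in {1,…,W}. Min-sum disjoint paths with p terminal pairs can be solved deterministically in time n^{O(g+p)}W^{O(1)}.

We do not settle the Clar and Fries problems for arbitrary plane graphs with few odd faces, or for fullerenes with face weights.

### Sources of ideas

Chains joining pentagons, together with a 3-colouring of the remaining faces, go back to Graver [10] and Hartung [11]. Tightening U-turns is familiar from homotopic wire routing [12]. Pfaffians were used for matchings with side constraints in [13]. Section 7 applies a technique that Kenyon [14] developed for spanning forests, based on work of Dyson [15] and of Fock and Goncharov [16].

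## 2. One matching problem for both numbers

Let L be the triangulation obtained from G by placing a vertex f in each face f and joining it to the vertices of that face. We call the edges of G *bonds* and the new edges *spokes*. Each of the 3n triangles has one bond and two spokes. The *triangles of f* are those containing f. A vertex of L is *special* if it is a special face. All other vertices are *regular* and have degree 6.

Let H be the truncation of L. Its 9n vertices are the half-edges of L, and its edges are of two kinds:

* a *link* joins the two halves of an edge of L;
* a *corner* joins the two half-edges at a vertex v of a triangle τ = avb. We write it as (v,τ) or ∠avb.

The corner (v,τ) is a *face corner* if v is a face of G, and a *vertex corner* otherwise. The graph H is plane. It has a hexagonal face H_τ for each triangle τ, made of three links and three corners. It also has a face H_v for each vertex v of L, made of the corners at v.

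Let N be a perfect matching of H. Let Y be the set of edges of L whose links are in N, and let y be its indicator vector. Edges outside Y are *free*. Each half of a free edge is covered by exactly one corner of N.

Put z_τ = 1 if the face corner of τ is in N, and z_τ = 0 otherwise. Define

$$Z(N)=\sum_\tau z_\tau,\qquad q_e=y_e+z_\tau+z_{\tau'},$$

where τ and τ′ are the two triangles on the bond e.

**Definition.** N is *admissible* if there are numbers r_τ ∈ {−1,0,1} such that

1. r_τ = 0 on the triangles of special faces;
2. r_τ = −r_τ′ whenever τ and τ′ share a spoke;
3. q_e ≡ r_τ + r_τ′ (mod 3) whenever τ and τ′ share the bond e.

**Theorem 4.** Let Z_max and Z_min be the extreme values of Z over admissible perfect matchings of H. Then

$$\mathrm{Cl}(G)=\frac{Z_{\max}-n}{3},\qquad \mathrm{Fr}(G)=\frac{n-Z_{\min}}{3}.$$

We prove "≤" in this section and "≥" in Sections 3–5. Let m denote the number of bonds in Y.

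**Lemma 5.** For every v ∈ V(G) we have Σ_{e∋v} q_e = 3. Moreover, Y contains 2m spokes, and m + Z = 3n/2.

*Proof.* Each corner at v covers one bond and one spoke. So Y contains equally many bonds and spokes at v, and hence 2m spokes in total.

If τ and τ′ are the triangles on the spoke fv, then its half at f gives y_{fv} + z_τ + z_τ′ = 1. Summing over the three spokes at v proves the first claim. Summing that claim over v gives m + Z = Σ q_e = 3n/2. ∎

If the face H_τ, or the face H_v of a regular vertex v, alternates for N, we may *flip* it by exchanging its matched and unmatched edges. **Flips preserve admissibility:**

* Flipping H_τ leaves q unchanged, and we keep r. It raises Z by 1 if it replaces links by corners, and lowers Z by 1 otherwise.
* Flipping H_v for v ∈ V(G) changes neither q nor Z, and we keep r.
* Flipping H_f for a regular face f leaves Z unchanged. It changes z by an alternating pattern of ±1 around f. We add the same pattern to r, modulo 3.

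**Lemma 6.** Z_max ≥ n + 3Cl(G) and Z_min ≤ n − 3Fr(G).

*Proof.* By Petersen's theorem, G has perfect matchings. Let M be one, and let 𝒞 be a set of disjoint M-alternating regular faces. Let A consist of the edges of M that lie on no member of 𝒞.

Let Y consist of A and, at each end of each edge e ∈ A, the spoke to the face not containing e. Every v ∈ V(G) meets either no edge of Y or two opposite ones. So the remaining half-edges at v can be matched by corners.

For f ∈ 𝒞, take the face corners of those triangles of f whose bond is in M. For f ∉ 𝒞, take those whose bond is in A or lies on a member of 𝒞. Since G is cubic, each free spoke at f is covered exactly once.

Off the faces of 𝒞 we have q_e ∈ {0,3}. Around each member of 𝒞, q alternates between 2 and 1. So this perfect matching of H is admissible. It has m = n/2 − 3|𝒞|, and hence Z = n + 3|𝒞|.

For the second inequality, take 𝒞 = ∅, so that Z = n. Let f be an M-alternating regular face. Each triangle of f whose bond is not in M has both its vertex corners in N. After flipping H_f, each of these three triangles has all three corners in N. Flipping them lowers Z by 3. This deletes only corners in triangles of f, so it can be done for every alternating regular face. ∎

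## 3. Rounding, labels and offsets

Let N be admissible, with r as in the definition. For a bond e with triangles τ and τ′, put

$$x_e=(q_e-r_\tau-r_{\tau'})/3 .$$

This is an integer and is at least −2/3, so it is nonnegative. By Lemma 5 and condition 2, the x_e sum to 1 at every vertex. Hence **x is the indicator vector of a perfect matching M of G**. We will show that M solves the Clar problem when Z is maximum, and the Fries problem when Z is minimum.

### Labels

The *label* of τ is ℓ_τ = (z_τ − r_τ) mod 3 ∈ {0,1,2}. Flipping H_v changes no label, and flipping H_τ changes only ℓ_τ. Let T_j be the number of triangles with label j.

The labels on the two sides of an edge a sum modulo 3 to −y_a if a is a bond, and to 1 − y_a if a is a spoke. So the possible pairs of labels, which we call *types*, are:

| | free | in Y |
|---|---|---|
| bond | {0,0}, {1,2} | {1,1}, {0,2} |
| spoke | {0,1}, {2,2} | {0,0}, {1,2} |

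For the labels 0, 1, 2, the integer z_τ − r_τ equals 0, 1, 3z_τ − 1 respectively. The table therefore gives:

**(M)** A bond is in M if and only if it has type {1,1}, or it is the bond of a triangle with ℓ = 2 and z = 1.

### Offsets

For a side a of τ, the *offset* ε(a,τ) ∈ {−1,0,1} is congruent modulo 3 to ℓ_τ if a is a spoke, and to ℓ_τ − 1 if a is a bond. The offset of a corner (v,τ) is the offset of the side of τ opposite v.

Call a regular vertex *straight* if it meets exactly two edges of Y and these are opposite. We use four facts.

**(E1)** The two offsets of an edge of Y are negatives of each other.

**(E2)** If τ and τ′ share a free edge, then opposite sides of the rhombus τ ∪ τ′ have opposite offsets, measured in τ and τ′.

**(E3)** Every corner of N at a special vertex, and every edge of Y at a special vertex, has offset 0.

**(E4)** At a straight vertex, the two edges of Y have the same offset on a given side, and the two corners of N have opposite offsets.

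Facts (E1) and (E2) are read from the table. For (E2), note that two opposite sides are both spokes if the shared edge is a bond, and are one spoke and one bond otherwise. Fact (E3) holds because ℓ = z on special faces. Fact (E4) follows from (E2), applied to the four free edges at the vertex, and (E1).

### Strips

A *strip* of length t is a sequence of triangles Δ₀, ∇₁, Δ₁, …, ∇_{t−1}, Δ_{t−1}, where Δ_i = v_i v_{i+1} w_i and ∇_i = w_{i−1} v_i w_i. They are arranged as follows.

```
     u0    u1    u2
  v0 -- v1 -- v2 -- v3
    \  /  \  /  \  /
     w0 -- w1 -- w2
        p1    p2
```

The other triangle on v_i v_{i+1} has third vertex u_i. The other triangle on w_{i−1} w_i has third vertex p_i. A strip may meet itself, so these vertices need not all be distinct.

## 4. The Clar number

In this section N is admissible and Z(N) = Z_max.

A *run* is a maximal trail in Y whose inner vertices are straight. We ignore cycles consisting entirely of straight vertices. By (E4) and (E1), the offset is constant along each side of a run, and the two sides have opposite offsets.

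A run v₀…v_t is a *U-turn* if, for the strip along one of its sides, v₀w₀ and v_t w_{t−1} are in Y and (v₀,w₀) ≠ (v_t,w_{t−1}) as ordered pairs.

**Lemma 7.** Every U-turn has offset 0.

*Proof.* Over all admissible N with Z = Z_max, choose a U-turn with nonzero offset and least length t. If t = 1, all sides of Δ₀ are in Y, and flipping Δ₀ raises Z. So t ≥ 2.

Since v₁ is straight, ∠w₀v₁w₁ ∈ N. Since w₀v₁ is free and w₀v₀ ∈ Y, also ∠v₁w₀w₁ ∈ N. In particular w₀w₁ is free.

The half of v₁w₁ at w₁ is covered by ∠w₀w₁v₁ or by ∠v₁w₁v₂. The latter corner has nonzero offset, so in that case w₁ is regular by (E3). If moreover w₁ meets no edge of Y, we flip H_{w₁} to obtain the former corner. Two cases remain.

*Case A: ∠v₁w₁v₂ ∈ N and w₁ meets Y.* Then w₁v₂ is free, so t ≥ 3. Also ∠w₀w₁p₁ ∈ N, so the edges of Y at w₁ are exactly w₁w₂ and w₁p₂.

Follow the run that starts with w₁w₂. Suppose it reaches w_i along w_{i−1}w_i, with i ≤ t − 1. Since v_i w_i is free, ∠v_i w_i v_{i+1} ∈ N. Hence w_i is regular by (E3). Also i ≤ t − 2, because w_{t−1}v_t ∈ Y. If w_i p_i is free, it is matched with w_i p_{i+1}. Then w_i is straight and the run continues to w_{i+1}.

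So the run ends at some w_i with i ≤ t − 2 and w_i p_i ∈ Y. We cannot have (w_i,p_i) = (w₁,p₂), since the run would then use w₁w₂ twice. It is therefore a shorter U-turn. Its offset is nonzero by (E2), a contradiction.

*Case B: all three corners of ∇₁ are in N.* Flip ∇₁ and then Δ₀. This preserves Z and the label of Δ₁. In Y it replaces v₀v₁ and v₀w₀ by v₁w₁ and w₀w₁. We exhibit a shorter U-turn whose strip starts with Δ₁, which is a contradiction.

None of v₂,…,v_{t−1} equals v₀, which was not straight, or v₁, since a run repeats no edge. None equals w₁ either: had w₁ been straight, then w₁v₂ ∈ Y, which is false when t ≥ 3.

Suppose one of them equals w₀. Then w₀v₀ is the last edge of the run, so (v_{t−1},v_t) = (w₀,v₀). All the Δ_i lie on the same side of the directed walk w₀,v₀,…,v_t,w_{t−1}. Therefore Δ_{t−1} = Δ₀ and w_{t−2} = w₁. After the flips, v₁…v_{t−1} is a U-turn.

Otherwise v₁…v_t is a U-turn after the flips, provided v_t w_{t−1} was not deleted. There are four possible values of (v_t,w_{t−1}) to exclude:

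* (v₀,w₀) is excluded by the definition of a U-turn.
* (v₁,v₀) is excluded because v₁ was straight.
* (v₀,v₁) would give Δ_{t−1} = Δ₀ and v_{t−1} = w₀, which is the previous situation.
* (w₀,v₀) would give Δ_{t−1} = Δ₀, making the free edge v₁w₀ the last edge of the run. ∎

Let 𝒞 be the set of faces all of whose triangles have label 2. Special faces have only labels 0 and 1, so the members of 𝒞 are regular. No bond has type {2,2} and G is cubic, so they are pairwise disjoint. Their spokes are all free, so each has three face corners in N and is M-alternating by (M).

**Proposition 8.** |𝒞| ≥ (Z_max − n)/3.

*Proof.* At a regular vertex that is not straight, Y consists of 0, 2, 4 or 6 consecutive edges. Split them into pairs of consecutive edges, called *turns*. A turn consists of two sides a, a′ of a triangle τ. Give it the weight ε(a,τ) + ε(a′,τ).

*The total weight is zero.* Each of its terms belongs to an end of a run. A run with a special end has offset 0 by (E3). Any other run has a turn at both ends. If these turns lie on opposite sides of the run, its two terms cancel. If they lie on the same side, the run is a U-turn and Lemma 7 applies.

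We now count the total weight in another way. Let b be the number of bonds of type {0,2}, and s the number of spokes of type {1,2}. These are exactly the edges of Y with nonzero offset. Counting triangles through their bonds and through their spokes gives

$$T_1-T_2=2m-3b,\qquad 2(T_0-T_1)=4m-3s .$$

Since T₀ + T₁ + T₂ = 3n, we obtain

$$T_2=n-2m+2b+s/2. \tag{1}$$

*Turns at vertices of G.* Such a turn has weight −1, 1, 0 when its triangle has label 0, 1, 2. In each case the weight equals

[the spoke has nonzero offset] − [the bond has nonzero offset].

The same difference is 0 at a straight vertex, by (E4). So these turns have total weight s − 2b.

*Turns at a face f ∉ 𝒞.* We claim that their total weight is at least T₂(f) − 3s(f)/2, where both counts are restricted to f.

If f is special or meets no edge of Y, both sides are 0. Otherwise the spokes in Y cut the triangles of f into sectors of odd size. Within a sector, the labels are all 2 or they alternate between 0 and 1. So the first and last labels of a sector agree. Hence the spokes of f in Y either all have type {0,0}, and both sides are 0, or they all have type {1,2}.

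In the second case, T₂(f) − 3s(f)/2 is the sum of (size − 3) over the sectors labelled 2. A turn has weight −2 if its triangle is such a sector, and +2 otherwise. If a sector labelled 2 has size 5, both sides equal 2. If not, the sum is −2 times the number of sectors of size 1 labelled 2. The claim follows.

Faces in 𝒞 have no turns. Adding up and using (1),

$$0\ \ge\ (s-2b)+(T_2-6|\mathcal C|)-3s/2\ =\ n-2m-6|\mathcal C| .$$

By Lemma 5, n − 2m = 2(Z − n). ∎

## 5. The Fries number

In this section N is admissible and Z(N) = Z_min. Every such N satisfies:

**(∗)** No triangle has all three corners in N.

Call two corners of N *consecutive* if they cover the two halves of a free edge. Draw each corner as a segment joining the midpoints of its two edges. The corners of N then form disjoint closed curves.

Two consecutive corners in the same triangle form a *bend*. Two consecutive corners in different triangles have opposite offsets, by (E2). Cutting the curves at their bends produces *rows*, and leaves the curves without bends intact.

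A row is *odd* if it has an odd number of corners. The bends at the two ends of a row turn the same way if the row is odd, and opposite ways if it is even.

**Lemma 9.** The corners of an odd row have offset 0.

*Proof.* Over all admissible N with Z = Z_min, choose a counterexample R with the fewest corners, say 2t − 1. Then R consists of the corners (w_i,Δ_i) and (v_i,∇_i) of a strip. Its bends give (v₀,Δ₀), (v_t,Δ_{t−1}) ∈ N, so v₀v₁ and v_{t−1}v_t are free. By (∗), t ≥ 2. By (E3), v₁,…,v_{t−1} are regular.

Since v₀v₁ is free and ∠w₀v₁w₁ ∈ N, we have ∠v₀v₁u₀ ∈ N. If also ∠u₁v₁v₂ ∈ N, then flipping H_{v₁} would violate (∗) in Δ₀. So v₁u₁ and v₁v₂ are in Y. In particular t ≥ 3.

*Case A: u₁v₂ is free.* Both corners covering this edge lie in the triangle u₁v₂u₂. So a row starts with ∠u₁v₂u₂. Its offset is nonzero, by (E4) at v₂.

Suppose this row reaches ∠u_{i−1}v_i u_i with i ≤ t − 1. Then v_i has two opposite corners in N. So v_i v_{i+1} ∈ Y, and hence i ≤ t − 2. The row either ends here or continues with ∠v_i u_i v_{i+1}. In the latter case it must also continue with ∠u_i v_{i+1} u_{i+1}, because v_i v_{i+1} ∈ Y.

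The row therefore ends at some ∠u_{i−1}v_i u_i with i ≤ t − 2. It is odd and shorter than R, a contradiction.

*Case B: u₁v₂ ∈ Y.* Flip the triangle v₁v₂u₁, then H_{v₁}, then Δ₀. This preserves Z, and the surviving corners keep their offsets.

Let R′ be the row that meets R at the bend in Δ₀. Exactly four corners of N are lost. Two are the first two corners of R. The other two are (v₀,Δ₀) and ∠v₀v₁u₀, the first two corners of R′ counted from that bend. The new corners include (v₁,Δ₁) and ∠u₀v₁u₁.

If R′ = R, then 2t − 5 corners of R remain. They form a row, with bends at these two new corners.

If R′ ≠ R, then 2t − 3 corners of R remain, starting at a bend with (v₁,Δ₁). They form a row unless (v_t,Δ_{t−1}) was lost. That would mean that R′ has exactly two corners and that R ∪ R′ is a closed curve. Its two bends would then turn the same way, as R is odd, and opposite ways, as R′ is even. This is impossible in the plane.

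In both situations we obtain a shorter odd row with nonzero offset, a contradiction. ∎

**Proposition 10.** At least (n − Z_min)/3 regular faces are M-alternating.

*Proof.* Let F_j and V_j count the face corners and the vertex corners of N in triangles with label j. Let D count the bonds of type {1,2}.

Offsets sum to zero on even rows and on curves without bends. By Lemma 9 they therefore sum to zero over all corners of N:

$$V_1-V_2+F_2-F_0=0 .$$

Counting the two halves of the spokes of type {2,2} gives V₂ = 2F₂. Counting the halves of the bonds of type {1,2} gives V₁ + V₂ = 2D.

Call a triangle *bad* if it has label 1 and a free bond, or label 0 and z = 1. There are B = D + F₀ bad triangles. The three equations above give

$$V_1=2B/3. \tag{2}$$

Let κ be the number of faces on which r ≠ 0. The triangles with r = −1 are those with (z,ℓ) = (0,1) or (1,2). So 3κ = T₁ − F₁ + F₂. By (M), n/2 = (T₁ − D)/2 + F₂. Since Z = F₀ + F₁ + F₂, we get

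$$n-Z=3\kappa-B. \tag{3}$$

For a face f, put

φ(f) = [r ≠ 0 on f] − B(f) + V₁(f),

with the counts restricted to the triangles of f. By (2) and (3), Σ_f φ(f) = (n − Z)/3. It suffices to show that φ(f) > 0 only if φ(f) = 1 and f is regular and M-alternating.

A triangle with label 1 and a vertex corner in N has a free bond, so it is bad.

Suppose r = 0 on f. Then every triangle of f with label 1 has its face corner in N. By (∗) it has at most one vertex corner in N. So φ(f) ≤ 0.

Suppose r ≠ 0 on f, so that f is regular. Its bad triangles are those with r = −1, z = 0 and a free bond, and those with r = 1 and z = 1.

A corner counted by V₁(f) lies in a bad triangle of the first kind and covers half of a spoke. The other half of that spoke is covered by the face corner of the neighbouring triangle, which is bad of the second kind. So V₁(f) is at most the number of spokes of f lying between two bad triangles. There are three possibilities.

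* If 0 < B(f) < 6, then V₁(f) ≤ B(f) − 1, so φ(f) ≤ 0.
* If B(f) = 6, then φ(f) > 0 forces V₁(f) = 6. Flipping H_f would then violate (∗).
* If B(f) = 0, then φ(f) = 1. The bond e of each triangle with r = −1 has q_e ≥ 1. So 3x_e ≥ 1 + 1 − 1 > 0, and e ∈ M. Hence f is M-alternating. ∎

Lemma 6 and Propositions 8 and 10 prove Theorem 4.

## 6. Proofs of Theorems 1 and 2

### Proof of Theorem 1

Let K ⊆ 𝔽₃^{E(G)} be the space of vectors that sum to zero at every vertex. Its dimension is n/2 + 1 if G is bipartite, and n/2 otherwise. By Lemma 5, q mod 3 lies in K for every perfect matching N of H.

Let K₀ ⊆ K be spanned by the alternating ±1 vectors of the regular faces. By definition, N is admissible exactly when q mod 3 lies in K₀.

These n/2 + 2 − k vectors are independent. Indeed, take a vanishing combination and give the special faces coefficient 0. A face adjacent to a face with coefficient 0 also has coefficient 0, and the dual graph is connected.

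Thus d = dim K/K₀ ≤ k − 1, and d = 10 for fullerenes. By Gaussian elimination, find a linear map π: 𝔽₃^{E(G)} → 𝔽₃^d with K ∩ ker π = K₀.

Let ω be a primitive cube root of unity, let X be a variable, and let ξ ∈ 𝔽₃^d. For each bond e, write π(e) for the image of its unit vector. Weight the edges of H as follows:

* the link of a bond e gets weight ω^{ξ·π(e)};
* the face corners of the two triangles on e each get weight Xω^{ξ·π(e)};
* all other edges get weight 1.

A perfect matching N then has weight X^{Z(N)} ω^{ξ·π(q)}.

By Kasteleyn's theorem [17], a plane graph has an efficiently computable orientation in which all perfect matchings have the same sign in the Pfaffian of the weighted skew adjacency matrix. Let A_ξ be that matrix for H. Averaging over ξ removes exactly the inadmissible matchings:

$$P(X):=\sum_{N\text{ admissible}}X^{Z(N)}=\pm\,3^{-d}\sum_{\xi\in\mathbb F_3^d}\operatorname{Pf}A_\xi(X).$$

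The degree of P is at most 3n/2. Evaluating one Pfaffian at an integer X ≤ 3n/2 takes O(n³) operations in ℚ(ω), on numbers of polynomial size. So interpolation finds P with O(3^d n⁴) operations. Its highest and lowest degrees give Cl(G) and Fr(G), by Theorem 4.

To find an optimal N, go through the edges of H. Delete an edge whenever the relevant extreme coefficient of P stays nonzero without it. The remaining edges form N. Sections 3–5 then give M and the faces. ∎

### Proof of Theorem 2

Maximum independent set is NP-hard for 2-connected cubic plane graphs Q [18]. We modify the construction of [3].

For each edge e of Q, draw a short edge a_e b_e crossing it. Inside each face of Q, join the new vertices in a cycle. Discard Q. Each vertex v of Q now corresponds to a hexagon containing three of the edges a_e b_e.

Inside this hexagon, add a path of length 3 from a_e to b_e next to each of those three edges. This leaves a 12-gon C_v. Split every even face other than the C_v into two odd faces, by adding a path of length 3 between two vertices at distance two on its boundary. The resulting graph is 2-connected. Its only even faces are the C_v, and they are inner faces.

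The edges a_e b_e and the middle edges of the added paths form a perfect matching. Each V(C_v) is a union of its edges. So for an independent set I of Q, the disjoint faces C_v with v ∈ I can alternate simultaneously.

If u and v are adjacent in Q, then C_u and C_v share a vertex but no edge, so they cannot both alternate. The Fries number therefore equals the independence number of Q. ∎

## 7. Shortest disjoint paths: proof of Theorem 3

We may assume that the graph is simple and connected and that the terminals s_i, t_i are distinct. For each i, add a new path of two unit edges from s_i to t_i, drawn over a new handle. Let e_i be one of its edges. This gives a simple graph Γ with lengths w on a surface Σ of genus h = g + p. We seek disjoint cycles C₁,…,C_p of minimum total length such that C_i contains e_i and no other e_j.

A meridian of the i-th handle crosses Γ once, in e_i. Intersection numbers modulo 2 are homotopy invariants. Hence:

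**(H)** Whether a cycle of Γ contains e_i depends only on its free homotopy class in Σ.

Choose a triangulation of Σ with a single vertex, not on Γ. Call its 6h − 3 edges *arcs*. We require the arcs to cross the edges of Γ transversally, at most β = poly(n,h) times in total.

Such a triangulation is found in polynomial time. Add temporary edges to make the embedding cellular. A tree–cotree decomposition gives 2h loops, based in one face and each crossing every edge at most twice, that cut Σ into a 4h-gon. Triangulate this polygon by diagonals drawn close to its boundary.

### Traces distinguish systems of curves

This is the leading-term argument of [16]. We include it to make the algorithm explicit. Take a variable ζ_a for each arc a, and put

$$J=\begin{pmatrix}0&-1\\1&-1\end{pmatrix},\qquad X_a=\begin{pmatrix}0&\zeta_a\\-\zeta_a^{-1}&0\end{pmatrix}.$$

Both matrices have determinant 1. Moreover J³ = I, X_a⁻¹ = −X_a, and

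$$JX_a=\begin{pmatrix}\zeta_a^{-1}&0\\ \zeta_a^{-1}&\zeta_a\end{pmatrix},\qquad J^{-1}X_a=-\begin{pmatrix}\zeta_a^{-1}&\zeta_a\\0&\zeta_a\end{pmatrix}. \tag{4}$$

Number the sides of each triangle 0, 1, 2, and fix a positive crossing direction for each arc. For a path γ, let ρ(γ) be the ordered product of one factor for each crossing. If γ leaves a triangle by side i, crosses a, and enters a triangle by side j, the factor is J^i X_a^{±1} J^{−j}. The sign is given by the crossing direction.

Reversing γ inverts ρ(γ). So the trace of a closed curve does not depend on its direction or its starting point.

Consider a system of disjoint simple closed curves. Suppose a piece of a curve enters and leaves a triangle by the same side. Push an innermost such piece across that side. This removes two crossings whose factors cancel, so no trace changes. Whenever a curve lies inside one triangle, call it *trivial* and discard it. Its trace is 2.

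This process ends with a *normal* system, in which every piece joins two different sides of a triangle. Let c be the vector of its crossing numbers with the arcs. In a triangle whose sides have crossing numbers c₀, c₁, c₂, exactly (c₀ + c₁ − c₂)/2 pieces join sides 0 and 1, and similarly for the other pairs. So c determines the normal system up to isotopy, and the system can be constructed from c. Let Θ_c be the product of the traces of its curves.

Up to sign, each of these traces is the trace of a product of matrices from (4). In these matrices the first column carries ζ_a⁻¹ and the second carries ζ_a. Therefore

$$\Theta_c=\pm\,\zeta^{c}+(\text{terms }\zeta^{c'}\text{ with }c'\le c,\ c'\ne c). \tag{5}$$

In particular, the Θ_c are linearly independent.

We say that the original system has *class* c. If j of its curves are trivial, the product of its traces is 2^j Θ_c. This also shows that the class is well defined.

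### The Pfaffian

We use Dyson's identity [15] (see also [14]). Let Q be a square matrix of 2×2 blocks in which Q_{vu} is the adjugate of Q_{uv}. Let Ω be block diagonal with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then ΩQ is skew-symmetric, and

$$\operatorname{Pf}(\Omega Q)=\sum_\sigma \operatorname{sgn}\sigma\prod_{(v_1\dots v_j)}\tfrac12\operatorname{tr}\,(Q_{v_1v_2}\cdots Q_{v_jv_1}),$$

where σ ranges over permutations and the product is over the cycles of σ.

Let x be a variable. Take Q_{vv} = I, take Q_{uv} = −x^{w(uv)}ρ(uv) for each edge uv of Γ, and let the other blocks be zero. Each cycle of Γ occurs with two orientations, so

$$\operatorname{Pf}(\Omega Q)=\sum_{\mathcal F}\ \prod_{e\in\mathcal F}\bigl(-x^{2w(e)}\bigr)\prod_{C\in\mathcal F}\bigl(-x^{w(C)}\operatorname{tr}\rho(C)\bigr)=\sum_c P_c(x)\,\Theta_c .$$

Here 𝓕 ranges over the families of pairwise vertex-disjoint single edges e and cycles C of Γ. The polynomial P_c collects the families whose cycles have class c.

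Deleting a single edge or a trivial cycle from 𝓕 preserves its class and lowers its degree in x. So the families of class c with least degree contain neither. They all have the same number of cycles, and hence contribute with the same sign.

Consequently, **P_c ≠ 0 if and only if Γ contains disjoint cycles of class c, and the lowest degree of P_c is their minimum total length.**

### The algorithm

In Pf(ΩQ), each of the 6h − 3 variables ζ_a has exponents in [−β,β], and x has degree O(nW). So interpolation computes this Laurent polynomial in time n^{O(h)}W^{O(1)}.

At most (β+1)^{6h−3} classes c can occur. Compute their polynomials Θ_c. By (5), a triangular linear system then gives all the P_c within the same time bound.

For each c with P_c ≠ 0, go through the edges of Γ. Delete an edge whenever P_c stays nonzero with the same lowest degree. What remains is a shortest family of disjoint cycles of class c. Among the families so found that have the required form C₁,…,C_p, output a shortest one. If there is none, report that no solution exists.

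To see that this is correct, let c be the class of an optimal solution. By (H), none of its cycles is trivial. The family found for c has no trivial cycle and is no longer than the optimum. Its cycles are homotopic, one for one, to those of the optimal solution. By (H), it has the required form. Removing the p added paths gives optimal disjoint paths. ∎
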